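# The trilinear Hilbert transform with arbitrary slopes, beyond the local L² range

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove sparse and $L^p$ bounds for the trilinear Hilbert transform with arbitrary distinct nonzero real slopes. The exponents cover a neighbourhood of the closure of the range previously known for the slopes $1,2,3$.

## 1. Results

For distinct nonzero reals $a_1,a_2,a_3$ and Schwartz functions $f_j$, let
$$T_a(f_1,f_2,f_3)(x)=\mathrm{p.v.}\int_{\mathbb R} f_1(x+a_1t)f_2(x+a_2t)f_3(x+a_3t)\,\frac{dt}t .$$

**Previous results.** Lacey and Thiele [LT] bounded the bilinear analogue. Tao [T], Zorin-Kranich [Z] and Durcik–Kovač–Thiele [DKT] proved estimates for truncated multilinear transforms, with constants that grow with the number of scales. For $a=(1,2,3)$, OpenAI [O1] proved the bound $L^3\times L^3\times L^3\to L^1$.

Hu [H] extended this, for the same slopes, to $p_j>2$ and $2/3<r<2$. He did so through a sparse bound with all four averaging exponents greater than $2$. This is the largest range I know of. Related ergodic theorems, including for other integer slopes, are in [O3]. Demeter [De] showed that boundedness fails for exponents near $1$.

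**Theorem 1.** There is an absolute $\varepsilon_0>0$ such that, for all distinct nonzero real $a_1,a_2,a_3$,
$$\|T_a(f_1,f_2,f_3)\|_r\lesssim\prod_{j=1}^3\|f_j\|_{p_j}$$
whenever
$$2-\varepsilon_0<p_j\le\infty,\qquad \frac1r=\sum_{j=1}^3\frac1{p_j},\qquad r<2+\varepsilon_0 .$$

Write $\langle f\rangle_{q,J}=(|J|^{-1}\int_J|f|^q)^{1/q}$.

**Theorem 2.** There is an absolute $\varepsilon_1>0$ with the following property. Suppose either that $q_0=\dots=q_3=2$, or that $|1/q_j-1/2|\le\varepsilon_1$ for all $j$ and $\sum_j1/q_j<2$. Then for bounded compactly supported $f_0$,
$$\Big|\int f_0\,T_a(f_1,f_2,f_3)\Big|\lesssim\sup_{\mathcal S}\sum_{I\in\mathcal S}|I|\prod_{j=0}^3\langle f_j\rangle_{q_j,I},$$
where $\mathcal S$ ranges over $3/4$-sparse collections.

**What is new.**

* The slopes are arbitrary, and may be irrational.
* The boundary of Hu's range is included. For instance, $L^2\times L^2\times L^2\to L^{2/3}$ and $L^2\times L^\infty\times L^\infty\to L^2$ hold.
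* The range contains exponents with all $p_j<2$, with $r<2/3$, and with $r>2$.
* The sparse bound holds at $q=2$, and with some averaging exponents below $2$.

The number $\varepsilon_0$ is small, and I do not obtain the full conjectured range.

**Method and credit.** The proof uses neither the theorems of [O1, H] nor an inverse theorem for Gowers norms. When one input is an *atom*, the four-linear form is a triangular Hilbert form (§4), which we estimate in Schatten norms (§3). A testing theorem (§5) reduces general inputs to atoms and uniform functions. Uniformity can then be improved by a power (§6), which closes an absorption argument (§7).

Section 3 develops the matrix energy and heat flow method of [O2], which descends from work of Kovač [K] and Durcik [Du]. The local forms, the absorption of an a priori constant and the inherited projections come from [O1]. Lemma 8 is a Hahn–Banach decomposition in the style of Gowers [G]. Lemma 11 uses the binary decomposition of Rademacher and Menshov.

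## 2. Local forms

Put $a_0=0$, $y_j=x+a_jt$ and $\partial_j=\partial_t-a_j\partial_x$, so that $\partial_jy_j=0$. A *bump at scale $\ell$* is a function supported in a ball of radius $O(\ell)$ whose derivatives of order $k$ are $O_k(\ell^{-k})$.

Fix a finite set $\mathcal D$ of intervals from a dyadic lattice. Its members are *cells* and its subsets are *families*. The *core* of a cell is its middle half. For each cell $I$, fix a bump $\Omega_I(x,t)$ at scale $|I|$, supported where all $y_j$ lie in the core. Set
$$H_I=|I|^2\iint(\partial_0\partial_1\partial_2\partial_3\Omega_I)\prod_{j=0}^3f_j(y_j)\,dx\,dt,\qquad \Lambda_{\mathcal I}=\sum_{I\in\mathcal I}|I||H_I|.$$
The four slots play symmetric roles, so we list inputs in any order. Constants never depend on $\mathcal D$. The exponent $\eta>0$ is arbitrarily small, and constants may depend on it.

Let $\operatorname{sh}\mathcal I=|\bigcup_{I\in\mathcal I}I|$, the *shadow* of $\mathcal I$. Let $\mathcal I^\uparrow$ consist of all bounded intervals, dyadic or not, that contain a cell of $\mathcal I$. Put
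$$\|f\|_{q,\mathcal I}=\sup_{J\in\mathcal I^\uparrow}\langle f\rangle_{q,J}.$$
We omit $q=2$, write $\|f\|_I$ for $\|f\|_{\{I\}}$, and call $\|f\|_{\mathcal I}$ the *size* of $f$.

Let $\mathcal M$ be the maximal operator and $\mathcal M_qf=(\mathcal M|f|^q)^{1/q}$. Then $\|f\|_I\le\inf_I\mathcal M_2f$. The weak type inequality gives, for $n\ge2$,
$$\int_E\mathcal M_2f\lesssim|E|^{1/2}\|f\|_2,\qquad \int_E\min(\mathcal M_2f,n)^2\lesssim\|f\|_2^2\log n+n^{-2}|E|.\tag{2.1}$$

Suppose $\Lambda_{\mathcal I'}\le M\operatorname{sh}\mathcal I'\prod_{j\in S}\|f_j\|_{\mathcal I'}$ for all $\mathcal I'\subset\mathcal I$. Sorting cells by the dyadic values of $\|f_j\|_I$ gives
$$\Lambda_{\mathcal I}\lesssim M\int_{\bigcup\mathcal I}\prod_{j\in S}\min(\mathcal M_2f_j,\|f_j\|_{\mathcal I}).\tag{2.2}$$

For inputs $g,g'$ in two slots, $[g,g']_{\mathcal I}$ denotes the least $M$ such that
$$\Lambda_{\mathcal I'}(g,g',f,f')\le M\operatorname{sh}\mathcal I'\,\|f\|_{\mathcal I'}\|f'\|_{\mathcal I'}$$
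for all $f,f'$ and all $\mathcal I'\subset\mathcal I$. We call it the *pair norm*, and use the same term for any bilinear forms indexed by cells.

**Proposition 3.** If all four sizes are at most $1$, then $\Lambda_{\mathcal I}\lesssim\operatorname{sh}\mathcal I$. If also $\|f_i\|_{1,\mathcal I}\|f_j\|_\infty\le\delta$ for some $i\ne j$, then $\Lambda_{\mathcal I}\lesssim\delta^c\operatorname{sh}\mathcal I$, with $c>0$ absolute.

**Deduction of Theorem 2.** We first show
$$\Lambda_{\mathcal I}\lesssim\operatorname{sh}\mathcal I\prod_j\|f_j\|_{q_j,\mathcal I}.\tag{2.3}$$
Only the case $\sum1/q_j<2$ needs proof. Normalize $\|f_j\|_{q_j,\mathcal I}=1$. Split $f_j$ into pieces where $|f_j|\approx2^{m_j/q_j}$, with $m_j=0$ covering $|f_j|\le1$. By Proposition 3, a quadruple of pieces contributes at most a constant times
$$2^{\sum_jm_j(1/q_j-1/2)-c(\max m_j-\min m_j)/2}\operatorname{sh}\mathcal I.$$
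This is summable if $\varepsilon_1<c/8$.

Within a maximal cell $R$, apply (2.3) to the functions $f_j1_R$ and to the cells not contained in
$$\bigcup_j\{\mathcal M_{q_j}(f_j1_R)>C\langle f_j\rangle_{q_j,R}\}.$$
This set has measure at most $|R|/4$. Iteration gives the sparse bound for $\Lambda_{\mathcal I}$.

The passage to $T_a$ is that of [H, §3]. Choose an odd $\varphi\in C_c^\infty$ with $\varphi'''(0)=1$, and $\phi\in C_c^\infty$ with $\sum_m\phi(x-m)=1$. For $w=\partial_0\partial_1\partial_2\partial_3[\phi(x)\varphi(t)]$,
$$\int_0^\infty\sum_mw(x/s-m,t/s)\frac{ds}{s^2}=\int_0^\infty\varphi^{(4)}(t/s)\frac{ds}{s^2}=-\frac1t .$$
Write $s=b2^n$ with $1\le b<2$. Each piece is a local kernel on a cell of length $Cs$ in one of three shifted lattices, and each cell is used boundedly often. The truncated kernels are odd and $O(1/|t|)$, so dominated convergence applies. ∎

**Deduction of Theorem 1.** Put $1/p_0=\max(0,1-1/r)$. One of the four numbers $1/p_j$ is at most $1/4$. Give that slot $1/q_j=1/2-\varepsilon_1$, and give the others $1/q_j=1/2+\varepsilon_1/4$. For small $\varepsilon_0$ we have $q_j<p_j$ for all $j$.

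If $r\ge1$, bound the sparse form by $\int\prod_j\mathcal M_{q_j}f_j$ and use Hölder's inequality. If $r<1$, put $F=\prod_{j\ge1}\mathcal M_{q_j}f_j$ and test against functions with $|f_0|\le F^{r-1}$. This gives
$$\int|T_a|F^{r-1}\lesssim\sup_{\mathcal S}\sum_{I\in\mathcal S}|I|\prod_{j\ge1}\langle f_j\rangle_{q_j,I}^r\lesssim\int F^r.$$
Hölder's inequality then yields $\|T_a\|_r\lesssim\|F\|_r$. ∎

The rest of the paper proves Proposition 3.

## 3. A triangular estimate

For $j\in\mathbb Z/3$, let $\mathcal H_j$ be a space of Hilbert-valued $L^2$ functions of $\xi_j\in\mathbb R$. Let $A_j$ be a locally Hilbert–Schmidt kernel from $\mathcal H_{j+2}$ to $\mathcal H_{j+1}$. Thus $A_j$ does not involve $\xi_j$. Let $\Pi=\{p\in\mathbb R^3:p_1+p_2+p_3=0\}$.

Consider finitely many *boxes* $Q=(p_Q,\ell_Q)\in\Pi\times(0,\infty)$. Assume that any ball of radius $\ell$ contains $O(1)$ centres of boxes with $\ell_Q\approx\ell$. Let $\Phi_Q$ be a bump at scale $\ell_Q$ around $p_Q$, and put
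$$\tau_Q=\int_{\mathbb R^3}(\partial_{\xi_1}\partial_{\xi_2}\partial_{\xi_3}\Phi_Q)\operatorname{tr}(A_1A_2A_3)\,d\xi .$$
Let $\|A_j\|_{s,Q}$ be the supremum over $\ell\ge\ell_Q$ of $\ell^{-1}$ times the Schatten $S^s$ norm of $A_j$ restricted to the square $|\xi_k-p_{Q,k}|\le\ell$, $k\neq j$.

**Proposition 4.** Suppose $\|A_j\|_{2,Q}\le\alpha_j(Q)$ for all $j$ and $Q$. Suppose also one of the following, with parameters in $(0,1]$:

1. $\|A_j\|_{4,Q}\le\beta_j\alpha_j(Q)$ for $j=1,2$, and $\beta=\beta_1\beta_2$;
2. $\|A_1\|_{\infty,Q}\le\beta\alpha_1(Q)$.

Put $\alpha_j^*(p)=\max_Q\alpha_j(Q)1_{|p-p_Q|\le\ell_Q}$. Then
$$\sum_Q\ell_Q^2|\tau_Q|\lesssim\beta^{1-\eta}\int_\Pi\alpha_1^*\alpha_2^*\alpha_3^* .$$

**Proof.** Sort the boxes by the dyadic values of the $\alpha_j$, apply Vitali's covering lemma, and rescale. We may then assume $\alpha_j=1$, $\ell_Q\le1$ and $|p_Q|\le2$. We must bound the sum by $C\beta^{1-\eta}$.

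The function $\delta(p)=\min_Q(\ell_Q+|p-p_Q|)$ is Lipschitz. Choose a cutoff $\omega\ge0$ on $\Pi\times(0,\infty)$ which equals $1$ where $|p|\le C$ and $\delta(p)/C\le s\le C$. It can be taken to vanish outside the same region with $2C$, and to satisfy $\iint|\nabla_{p,s}\omega|\,dp\,ds\lesssim1$. Write
$$\mathbf IF=\iint\omega F\,dp\,\frac{ds}s.$$

*Step 1: heat flow.* Fix $0<\epsilon\le1$. In Steps 1 and 2, constants may grow polynomially in $1/\epsilon$. Let $g_s$ be the Gaussian density of variance $s^2$.

Fix one variable, say $\xi_1$. Let $A,B$ be the two kernels involving it, in either order, viewed as maps into $\mathcal H_1$ after taking an adjoint. Multiply them by $g_{\epsilon s}(\xi_1-p_1)^{1/2}$ on the left and by $g_s(\xi_k-p_k)^{1/2}$ on the right. The resulting operators $M_A,M_B$ obey the assumed Schatten bounds on $\operatorname{supp}\omega$, by Gaussian decay. For $u,v\ge0$ put
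$$\rho_A=M_AM_A^*,\quad \rho_B=M_BM_B^*,\quad \mathbf R=[\sqrt uM_A,\sqrt vM_B],\quad\Gamma=\mathbf R^*\mathbf R,\quad\rho=u\rho_A+v\rho_B.$$
Let $D$ be multiplication by $(\xi_1-p_1)/(\epsilon s)$.

Let $q(x)=x/(1+x)$. For integers $m\ge1$, let $\psi_m(x)=\int_0^xq^m\le\min(x,x^{m+1})$. With $G=(1+\Gamma)^{-1}$, the Hessian of $\operatorname{tr}\psi_m$ at $\Gamma$ in a Hermitian direction $S$ is
$$h_m(\Gamma;S)=\sum_{i+j=m-1}\operatorname{tr}\big(q(\Gamma)^iGS\,q(\Gamma)^jGS\big).$$
Each term lies between $0$ and $h_1(\Gamma;S)=\|G^{1/2}SG^{1/2}\|_{S^2}^2$. Also, $h_1$ decreases as $\Gamma$ increases.

Let $\mathcal E_m(B,v)$ be the supremum of $\operatorname{tr}\psi_m(v\rho_B)$ on $\operatorname{supp}\omega$, computed with doubled Gaussian widths. We claim
$$\mathbf I\,h_m(\Gamma;\mathbf R^*D\mathbf R)\lesssim\mathcal E:=\mathcal E_1(A,u)+\mathcal E_m(B,v).\tag{3.1}$$

Put $e=\operatorname{tr}\psi_m(\Gamma)=\operatorname{tr}\psi_m(\rho)$. The operator $\Gamma$ is linear in the left Gaussian, and $\rho$ is linear in the right Gaussians. Since $s\partial_sg_s=s^2g_s''$,
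$$s\partial_se=s^2(\epsilon^2\partial_{p_1}^2+\partial_{p_2}^2+\partial_{p_3}^2)e-V-Y_A-Y_B.$$
Here $V=h_m(\Gamma;\mathbf R^*D\mathbf R)$, and $Y_A,Y_B$ are the quantities $h_m(\rho;s\partial_{p_k}\rho)$ for the right variables of $A,B$. The mixed derivative $Z=s^2\partial_{p_2}\partial_{p_3}e$ is the polarized Hessian, so $|Z|\le\sqrt{Y_AY_B}$.

Now use
$$\partial_{p_k}^2=\partial_{p_2}\partial_{p_3}+(\partial_{p_k}-\partial_{p_2})\partial_{p_k}+(\partial_{p_k}-\partial_{p_3})\partial_{p_2}.$$
The derivatives in parentheses are tangent to $\Pi$, so we integrate them, and $\partial_s$, by parts. We have $e+s|\nabla_pe|\lesssim\mathcal E$. This follows from convexity, from $s|g_s'|\lesssim g_{2s}$, and from the inequality $\operatorname{tr}(\psi_m'(\Gamma)S)\le\operatorname{tr}\psi_m(\Gamma+S)$ for $S\ge0$. Hence
$$\mathbf I(V+Y_A+Y_B)\le3\,\mathbf I|Z|+C\mathcal E.\tag{3.2}$$
Since $3|Z|\le Y_B+\frac94Y_A$, it remains to bound $\mathbf IY_A$. But $Y_A$ is at most $m$ times its value for $m=1$, $v=0$. In that case $Z=0$, and (3.2) gives the bound. This proves (3.1).

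*Step 2: a square function for case 2.* Suppose $B$ is the kernel $A_1$. We claim
$$\mathbf I\|M_A^*DM_B\|_{S^2}^2\lesssim\beta^{2-\eta}.\tag{3.3}$$
Write $(P,P')=\|P^{1/2}DP'^{1/2}\|_{S^2}^2$, which is additive and monotone in each positive argument. The left side of (3.1) dominates $\mathbf I(q(\rho)^m,q(\rho))$.

Fix a large integer $k$. Put $z=\beta^{-2+2/k}$ and $Q_v=q(u\rho_A+v\rho_B)$, where $u\ge1$. The derivative $\partial_v^kQ_v^k$ is a sum of words in $\rho_B$ and $(1+\rho)^{-1}$. Each word has $k$ letters $\rho_B$ and ends in $\rho_B(1+\rho)^{-i}$ with $i\ge1$. For $0<v\le kz$,
$$v(1+\rho)^{-i}\rho_B(1+\rho)^{-i}\le Q_v\le Q_{kz}.$$
Consequently $\|(\partial_v^kQ_v^k)x\|\lesssim\beta^{2k-1}v^{-1/2}\|Q_{kz}^{1/2}x\|$. Taking the $k$th finite difference with step $z$ gives
$$Q_0^{2k}\lesssim\sum_{j=1}^kQ_{jz}^{2k}+(z\beta^2)^{2k-1}Q_{kz}.$$

We also have $z\rho_B\lesssim Q_{jz}$, and
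$$\mathcal E_1(A,u)\lesssim u,\qquad\mathcal E_{2k}(B,jz)\lesssim(z\beta^2)^{2k}z\le1,\qquad(z\beta^2)^{2k-1}\mathcal E_1(B,kz)\lesssim1 .$$
So (3.1) yields $\mathbf I(q(u\rho_A)^{2k},\rho_B)\lesssim u/z$. With $m=1$ and $u=v=z$, it also yields $\mathbf I(q(z\rho_A),\rho_B)\lesssim1$. For bounded $x\ge0$,
$$x\lesssim\sum_{1\le u\le z,\ u\text{ dyadic}}u^{-1}q(ux)^{2k}+z^{-1}q(zx).$$
Therefore $\mathbf I(\rho_A,\rho_B)\lesssim z^{-1}\log(2z)$, which is (3.3).

*Step 3: reduction to Gaussian windows.* Fix $Q$ and write $\ell=\ell_Q$. Expand the heat evolution of $\Phi_Q$ in one variable from time $t_0$ back to time $0$, by Taylor's formula with integral remainder. Average over $t_0\in[\ell^2/2,\ell^2]$, and repeat in the other variables.

This represents $\tau_Q$ as an integral of triangular forms with kernels $\prod_j\sigma_jg'_{\sigma_j}(\xi_j-c_j)$. Here $\sigma_j\le\ell$ and $|c_j-p_{Q,j}|\lesssim\ell$. For any prescribed $n$, the measure can be taken to be dominated by
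$$C_n\prod_j(\sigma_j/\ell)^n\,\frac{dc_j}\ell\frac{d\sigma_j}{\sigma_j}.\tag{3.4}$$
Polynomial losses in $\ell/\sigma_j$ are therefore harmless, and we suppress them.

Let $M_j$ be $A_j$ weighted on both sides by the functions $g_{2\ell}(\xi_k-p_{Q,k})^{1/2}$. Each form equals $\operatorname{tr}(M_1D_3M_2D_1M_3D_2)$, where $D_j$ is a multiplication operator of norm $O(\ell/\sigma_j)$.

For dyadic $u\ge1$ put $t_j(u)=\min(u^{-1/2},\beta_ju^{-1/4})$. Here $\beta_3=1$, and in case 2 all $\beta_j=1$. Then $\mathcal E_1(A_j,t_j(u)^{-2})\lesssim u$. Let $M_j'$ be any spectral truncation of $M_j$ to singular values $O(t_j(u))$. Let $|||\cdot|||$ be the $L^2$ norm of the $S^2$ norm, taken with respect to $\sum_Q\ell_Q^2$ times (3.4). We claim
$$|||M_2'D_1M_3'|||\lesssim t_2t_3u^{1/2},\tag{3.5}$$
and the same after cyclic permutations.

Form $\mathbf R=[M_3/t_3,M_2^*/t_2]$. It is bounded on the truncated subspaces, so
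$$\|M_2'D_1M_3'\|_{S^2}^2\lesssim t_2^2t_3^2\,h_1(\mathbf R^*\mathbf R;\mathbf R^*D_1\mathbf R).$$
Inversion reverses the operator order. Hence $h_1(\Gamma;S)\lesssim h_1(\Gamma';S)$ if $\Gamma'\lesssim\Gamma$, and $h_1(W\Gamma W;WSW)\lesssim h_1(\Gamma;S)$ for bounded $W\ge0$.

Thus the last display is dominated by $t_2^2t_3^2$ times the integrand of (3.1), with $m=1$, at any $(p,s)$ satisfying
$$p\in\Pi,\qquad p_1=c_1,\qquad |p-p_Q|\lesssim\ell,\qquad 4\ell\le s\le8\ell,\qquad \epsilon s=\sigma_1.$$
Averaging over these points and summing in $Q$ proves (3.5). In the same way, (3.3) bounds the two products involving $M_1$ by $\beta^{1-\eta}$ in case 2.

*Step 4: summation.* Split $M_j=\sum_uM_j^u$ according to singular values in $(t_j(2u),t_j(u)]$. The term $u=1$ takes all larger values, which are $O(t_j(1))$. Group the terms of the trace by the smallest $u$ that occurs, and by the first position where it occurs.

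If that position is $3$, insert the pseudoinverse of $M_3^u$ between two copies of $M_3^u$. The group is then at most
$$Ct_3^{-1}\|D_3\|\,\|M_3^uD_2M_1'\|_{S^2}\|M_2'D_1M_3^u\|_{S^2}.\tag{3.6}$$
The other positions are symmetric. In case 1, (3.5) bounds the total by
$$\sum_uu\,t_1t_2t_3\le\sum_u\min(\beta,u^{-1/2})\lesssim\beta^{1-\eta}.$$

In case 2, the levels $u\gtrsim\beta^{-2}$ contribute $O(\beta)$ in the same way. At smaller levels $M_1^u=0$, so exactly one of the two products in (3.6) involves $M_1$. Each such level contributes $O(u^{1/2}\beta^{1-\eta}u^{-1/2})$, and there are $O(\log(2/\beta))$ of them. ∎

## 4. Atoms

### Definitions

A *class of atoms* assigns to each interval $J$ a set of $L^2$ functions supported in $J$. Each set is closed under conjugation and unimodular scalars. The associated seminorm is
$$P_{\mathcal I}(f)=\sup\Big\{|J|^{-1}\Big|\int fe\Big|:J\in\mathcal I^\uparrow,\ e\text{ an atom on }J\Big\}.$$
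Multiplying the atoms by a constant multiplies $P$ by that constant. A union of classes gives the maximum of the seminorms.

Let $\mathcal I[J]$ be the set of cells of $\mathcal I$ that meet $J$ and have length at most $4|J|$. Consider a finite sum $g=\sum t_ie_i$, with $t_i\ge0$ and $e_i$ an atom on $J_i$. It is *structured for $\mathcal I$* if every cell of $\mathcal I$ whose core meets $J_i$ belongs to $\mathcal I[J_i]$. Its *mass* is $\sum t_i|J_i|$.

Let $\mathcal X$ be the set of $\chi$ for which the largest distance in $\{0,1,\chi\}$ is at most $D_0$ times the smallest. Here $D_0$ is large in terms of the slopes. Write $J=P+P'$ with $|P|=|P'|$. For $\chi\in\mathcal X$, a kernel $B$ supported in $P\times P'$, and $\|b\|_2\le1$, put
$$\mathcal A(B,b)(x)=\int B(p,x-p)\,b(p+\chi(x-p))\,dp.$$
Then
$$|\mathcal A(B,b)(x)|\lesssim\widetilde B(x):=\Big(\int|B(p,x-p)|^2dp\Big)^{1/2},\qquad\|\widetilde B\|_2=\|B\|_{S^2}.$$

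We use three classes.

* An *X-atom* is $|J|^{1/2}\mathcal A(u\otimes v,b)$ with $\|u\|_2,\|v\|_2\le1$.
* An *N-atom* is $|J|^{1/2}\mathcal A(B,b)$ with $\|B\|_{S^{4/3}}\le1$.
* A *$Y^\lambda$-atom* is $|J|^{1/2}1_J(x)\iint c(h,\zeta)e^{2\pi i\zeta x}b(x+h)\,dh\,d\zeta$. Here $c$ is supported in $|h|\le|J|$, with $\|c\|_1\le1$ and $\|c\|_2\le1/\lambda$.

The seminorms are denoted $X,N,Y^\lambda$. Thus $X$ and $N$ are the suprema of $|J|^{-1/2}$ times the $S^\infty$ and $S^4$ norms of the kernels $f(p+q)b(p+\chi q)$ on $P\times P'$. In particular
$$X(f)\le N(f)\lesssim(X(f)\|f\|_{\mathcal I})^{1/2}\lesssim\|f\|_{\mathcal I},\qquad Y^\lambda(f)\le\|f\|_{\mathcal I}.$$

Use two of the $y_k$ as coordinates, and expand the kernel of $H_I$ in a Fourier series. For large $D_0$ this gives
$$|H_I|\lesssim X_{\{I\}}(f_j)\prod_{k\ne j}\langle f_k\rangle_I .\tag{4.1}$$

**The a priori constant.** Let $0<c_0<1$ be an absolute constant, to be chosen in §7. Let $K\ge1$ be the least number such that
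$$\Lambda_{\mathcal I}\le K\,\big(\min_jN_{\mathcal I}(f_j)\big)^{c_0}\operatorname{sh}\mathcal I\tag{4.2}$$
for all families and all inputs of size at most $1$. It is finite by (4.1), since $\mathcal D$ is finite. We call its consequence $\Lambda_{\mathcal I}\lesssim K\operatorname{sh}\mathcal I\prod\|f_j\|_{\mathcal I}$ the *$K$-bound*. Our goal is $K\lesssim1$.

### Atoms give triangular forms

Place $\mathcal A(u\otimes v,b)$ in slot $i$, and now write $x$ for $y_i$. The other inputs are functions of $t+s_kx$, where $s_1,s_2,s_3$ are the numbers $1/(a_j-a_i)$. With $h=p$, the factors $u,v,b$ are functions of $h+\sigma_kx$. The set $\{\sigma_k\}$ is an affine image of $\{0,1,\chi\}$.

Match the factors to the inputs so that the points $(s_k,\sigma_k)$ are not collinear. Define coordinates by
$$(x,t,h)=-\sum_k\frac{\xi_k}{s_k}(1,-s_k,-\sigma_k).$$
Then $t=\xi_1+\xi_2+\xi_3$. On functions of $(x,t)$, the derivatives $\partial_{\xi_k}$ are the three $\partial_j$ with $j\ne i$.

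The product $A_k$ of the $k$th input and its matched factor does not involve $\xi_k$. After rescaling, it has the form $f(p+q)b'(p+\chi_kq)$. Here $\chi_k$ is the ratio of the slopes of the two sides at the $k$th vertex of the triangle with vertices $(s_k,\sigma_k)$.

**Lemma 5.** For large $D_0$, some matching has all $\chi_k\in\mathcal X$. Moreover, a factor with the largest or smallest $\sigma$ can be matched to any prescribed input, with all $\chi_k$ in a fixed compact subset of $\mathbb R\setminus\{0,1\}$.

**Proof.** Normalize the triples affinely to $\{0,d,1\}$ and $\{0,\epsilon,1\}$, with $0<d\le1/2$ and $1/D_0\le\epsilon\le1/2$.

If $\epsilon\le d/2$, use the vertices $(0,0),(d,\epsilon),(1,1)$. The slope ratios exceeding $1$ lie in $[1+d/2,1/\epsilon]$, which is contained in $\mathcal X$ when $D_0\ge4/d$. The set $\mathcal X$ is invariant under inversion.

If $\epsilon>d/2$, use $(0,\epsilon),(d,0),(1,1)$. The slopes are $-\epsilon/d$, $1-\epsilon$ and $1/(1-d)$. Their ratios stay in a compact subset of $\mathbb R\setminus\{0,1\}$ depending only on $d$.

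For the last assertion, label the prescribed pair $1$. The two available matchings give $\chi_1=c\gamma$ and $\chi_1=c/\gamma$. Here $c$ depends only on the slopes, and $\gamma=(\sigma_3-\sigma_1)/(\sigma_2-\sigma_1)$ is positive and bounded away from $1$. So one of the two triangles is uniformly nondegenerate. ∎

Rescale so that $|J|=1$. For $I\in\mathcal I[J]$, multiply $|I|\partial_i\Omega_I$ by a partition of unity in $h$ at scale $|I|$. This produces bumps $\Phi_Q$ with $\ell_Q=C|I|$, and
$$|I|H_I=c\sum_{Q\text{ over }I}\ell_Q^2\tau_Q .\tag{4.3}$$

Let $\alpha_k(Q)$ be the supremum of the $L^2$ averages of the $k$th factor, over intervals of length at least $|I|$ centred at its argument at $p_Q$. If $f$ is the matched input, then $\|A_k\|_{2,Q}\lesssim\|f\|_I\alpha_k(Q)$. When $\chi_k\in\mathcal X$, we also have
$$\|A_k\|_{4,Q}\lesssim N_{\mathcal I}(f)\alpha_k(Q),\qquad\|A_k\|_{\infty,Q}\lesssim X_{\mathcal I}(f)\alpha_k(Q).$$

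The function $\alpha_k^*$ is dominated by $\mathcal M_2$ of the factor, and this lies locally in every $L^s$ with $s<2$. Young's inequality therefore shows that
$$W(x)=1_{CJ}(x)\int_{CP}\mathcal M_2u(h)\,\mathcal M_2v(x-h)\,\mathcal M_2b(h+\chi(x-h))\,dh\tag{4.4}$$
satisfies $\int W\lesssim\|u\|_2\|v\|_2$. Proposition 4 and linearity now give the following.

**Lemma 6.** Let $g$ be X-structured for $\mathcal I$. There is $W_g\ge0$ with $\int W_g\lesssim\operatorname{mass}(g)$ such that, for $\mathcal I'\subset\mathcal I$ and $f,f',f''$ of size at most $1$ on $\mathcal I'$,
$$\Lambda_{\mathcal I'}(g,f,f',f'')\lesssim\beta^{1-\eta}\int_{\bigcup_{I\in\mathcal I'}CI}W_g .$$
Here $\beta$ may be either $X_{\mathcal I'}(f)$ or $N_{\mathcal I'}(f)N_{\mathcal I'}(f')$.

We say that $g$ has *density at most $M$* if $\inf_I\mathcal MW_g\le M$ for every cell of the family. The integral above is then $O(M\operatorname{sh}\mathcal I')$.

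**Lemma 7.** Let $e$ be a $Y^\lambda$-atom on $J$, with $\lambda\le1/2$. If $r,f,f'$ have size at most $1$ and $X_{\mathcal I}(r)\le\lambda$, then
$$\Lambda_{\mathcal I[J]}(e,r,f,f')\lesssim K\lambda^{1-\eta}|J|.$$

**Proof.** Take $|J|=1$. At most two cells of each length are not contained in $J$. By (4.1) they contribute $O(\lambda\sum|I|^{1/2})=O(\lambda)$. For the other cells we drop the factor $1_J$.

Use the coordinates above, matching $r$ with $b(x+h)$ and both other inputs with $h$. Thus $\sigma=(1,0,0)$, and $\chi_1\in\mathcal X$ for large $D_0$. Since $x$ is a linear combination of the arguments of $f$ and $f'$, the exponential splits between $A_2$ and $A_3$. Split $c$ between them into two factors of modulus $|c|^{1/2}$, and treat $\zeta$ as the Hilbert space index in $\mathcal H_1$. Then $\alpha_2^*\alpha_3^*\lesssim\mathcal M\mu(h)$, where $\mu(h)=\int|c|\,d\zeta$.

Let $E$ range over the components of $\{\mathcal M\mu>\lambda^{-4}\}$. Then $\sum|E|\lesssim\lambda^4$ and $\int_E\mu\le\lambda^{-4}|E|$. On a cell $I$, first remove from $c$ the pieces $c_E=c1_E(h)$ with $|E|\ge|I|$.

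Boxes that meet no removed $E$ see the original $c$, and have $\alpha_2\alpha_3\lesssim\lambda^{-4}$. By Proposition 4 they contribute at most
$$C\lambda^{1-\eta}\int_{|h|\le C}\min(\mathcal M\mu,\lambda^{-4})\,dh\lesssim\lambda^{1-2\eta}.$$

Any other nonzero box meets an endpoint of a removed $E$. For such a box, Hölder's inequality for Schatten norms gives $|\tau_Q|\lesssim\lambda\cdot\lambda^{-4}\alpha_1(Q)$. These boxes contribute
$$\lesssim\sum_E\ \sum_{\ell\le|E|,\ \ell\text{ dyadic}}\ell\lambda^{-3}\lesssim\lambda.$$

Finally, the operator $P_Eb=\iint c_Ee^{2\pi i\zeta x}b(x+h)$ has Hilbert–Schmidt norm $\|c_E\|_2$. Group the cells of length at most $|E|$ into dyadic intervals $R$ with $|R|\approx|E|$. By the $K$-bound, (2.2) and (2.1), the piece $c_E$ contributes at most
$$CK\sum_R|E|^{1/2}\|1_RP_E\|_{S^2}\|b\|_{L^2(R+E)}\lesssim K|E|^{1/2}\|c_E\|_2 .$$
The sum over $E$ is $O(K\lambda^2\lambda^{-1})$. ∎

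## 5. A testing theorem

A *layering* of $\mathcal I$ is an ordered partition $\mathcal I_1,\dots,\mathcal I_n$ in which no cell lies in an earlier layer than a cell containing it.

**Lemma 8.** Given a class of atoms, a layering and $f\in L^2$, there are decompositions $f=g_m+\Delta_m+r_m$ such that:

* $g_m$ is structured for $\mathcal I_m$, with mass at most $\|f\|_2^2$;
* $P_{\mathcal I_m}(r_m)\le1$;
* $\|g_m\|_2^2$, $\|r_m\|_2^2$ and $\sum_m\|\Delta_m\|_2^2$ are $O(\|f\|_2^2)$.

**Proof.** Let $r_m$ be the nearest point to $f$ in the closed convex set $C_m=\{P_{\mathcal I_1\cup\dots\cup\mathcal I_m}\le1\}$, and let $r_0=f$. Put $g_m=f-r_{m-1}$ and $\Delta_m=r_{m-1}-r_m$. The sets $C_m$ decrease and contain $0$, so
$$\|\Delta_m\|_2^2\le\|f-r_m\|_2^2-\|f-r_{m-1}\|_2^2 .$$
This gives the norm bounds.

For $r\in C_{m-1}$ we have $\operatorname{Re}\langle g_m,r\rangle\le\operatorname{Re}\langle g_m,r_{m-1}\rangle\le\|f\|_2^2$. By the bipolar theorem, $g_m$ is a limit of finite sums of mass at most $\|f\|_2^2$. Their atoms live on intervals $J$ that contain a cell $I'$ of an earlier layer. Replace $g_m$ by such a sum and put the error into $\Delta_m$.

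No such $I'$ is contained in a cell $I\in\mathcal I_m$. So if $J$ meets the core of $I$, then $|J|\ge|I|/4$. ∎

**Proposition 9.** Let $f_2,f_3$ have size at most $1$ on $\mathcal I$, and fix a class of atoms. Suppose that
$$\Lambda_{\mathcal I'}(f_0,f_1,f_2,f_3)\le\epsilon|R|$$
for every dyadic $R$, every $\mathcal I'\subset\mathcal I$ inside $R$, and all $f_0,f_1$ of size at most $1$ on $\mathcal I'$, provided one of $f_0,f_1$

* **(a)** is structured for $\mathcal I'$ with mass at most $|R|$, or
* **(b)** has $P_{\mathcal I'}\le1$.

Then for every $L\ge2$,
$$[f_2,f_3]_{\mathcal I}\lesssim L^\eta(\epsilon+K/L).$$

**Proof.**

*Step 1: single cells.* Project $f_01_I$ onto $\{P_{\{I\}}\le1\}$ as in Lemma 8. The two parts are covered by (a) and (b). Hence $[f_2,f_3]_{\{I\}}\lesssim\epsilon$. The same bound holds for any family of disjoint cells.

*Step 2: merging layers.* Suppose a subfamily has a layering with $n\ge2$ layers, each of pair norm at most $M$. We claim that its own pair norm $M'$ satisfies
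$$M'\lesssim M\log n+n^3\epsilon.\tag{5.1}$$

It suffices to consider cells inside one cell $R$, and inputs $f_0,f_1$ supported in $R$ with size at most $1$. Decompose both inputs by Lemma 8. The cells on which some $g_m$ or $r_m$ has size exceeding $Cn$ have shadow at most $|R|/2$. They contribute at most $M'|R|/2$.

On the other cells of layer $m$, replacing $f_0$ and then $f_1$ by its $\Delta_m$ costs $O(n^2\epsilon|R|)$, by (a) and (b). By (2.2), Cauchy–Schwarz and (2.1), the terms with two $\Delta_m$ total $O(M|R|\log n)$. Absorbing $M'/2$ proves (5.1).

*Step 3: reduction to finding layers.* Fix cells inside a root $R$, normalized to $|R|=1$, and fix $f_0,f_1$ of size at most $1$. Restrict all inputs to $R$. The *cost* of discarding cells means their contribution to $\Lambda$ for these fixed inputs. We shall prove:

> **(F)** After discarding cells at cost $O(K/L)$, the rest has a layering with $L^{O(1)}$ layers, each of pair norm $O((\epsilon+K/L)\log L)$.

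The exponents $O(1)$ here may depend on $c_0$. Applying (5.1) a bounded number of times with $n\approx L^{\eta/4}$ then proves the proposition.

*Step 4: a way to choose layers.* Put $t(I)=\sum_{I'\supseteq I}|H_{I'}|$, summing over our cells. By the $K$-bound, the cells with $t(I)>KL$ have shadow $O(1/L)$. Discard them.

Given a subfamily and an integer $n$, divide $[0,KL]$ into $n$ equal intervals and group the cells by $t(I)$. Split each group into its maximal cells and the remaining cells. This is a layering with $2n$ layers. The layers of maximal cells are covered by Step 1. Call the other $n$ layers *main*.

Along any chain in a main layer, $\sum|H_I|\le KL/n$. So for any sets $E_m$, discarding the cells of the $m$th main layer that lie in $E_m$ costs at most
$$KL\cdot\frac1n\sum_m|E_m|.\tag{5.2}$$

We use this construction three times, each time subdividing the main layers already obtained. The number of layers stays $L^{O(1)}$. It therefore suffices each time to make the average of $|E_m|$ smaller than a prescribed power of $1/L$. All parameters below are sufficiently large fixed powers of $L$, unless specified otherwise.

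*Step 5: making $f_2$ structured.* Apply Lemma 8 to $f_2$ with the seminorm $L_1X$, where $L_1=L^{4/c_0}$, and take $n\approx L^4$. Let
$$E_m=\{\mathcal M_2\Delta_m>1/L\}\cup\{\mathcal M_2r_m>L\}.$$
The average measure is $O(L^{-2})$. On the remaining cells, (4.2) gives
$$[\Delta_m,f_3]\lesssim K/L,\qquad[r_m,f_3]\lesssim KL\,L_1^{-c_0/2}=K/L.$$
So on each main layer we may replace $f_2$ by an X-structured function of mass at most $L_1$. The error has pair norm $O(K/L)$.

*Step 6: separating the variables.* Fix one such layer and subdivide it by Step 4. Apply (4.3) to each atom. We describe an atom with $|J|=1$; summing over the atoms multiplies the integral bounds below by $L_1$.

Call a box *regular* if the two factors matched to $f_0,f_1$ have $\alpha(Q)\le\Theta$. By Proposition 4, the irregular boxes satisfy the estimate of Lemma 6 with $\beta=1$ and a function $W$ of integral $O(\Theta^{-1/2})$. Indeed, Young's inequality still bounds the integral of (4.4) when one maximal function is raised to the power $3/2$.

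Let $A$ be the kernel containing $f_3$. It has $\|A\|_{S^2}\lesssim1$. Repeat the proof of Lemma 8 in $L^2(\mathbb R^2)$, with the constraints
$$\|1_SA\|_{S^\infty}\le\operatorname{side}(S)/L_2 .$$
Here $S$ ranges over axis-parallel squares whose image under $y_3$ contains a cell of the current or an earlier layer. We get $A=A_m^{\rm s}+A_m^\Delta+A_m^{\rm r}$. The kernel $A_m^{\rm r}$ obeys the constraints and has bounded $L^2$ norm, and $\sum_m\|A_m^\Delta\|_2^2\lesssim1$. The kernel $A_m^{\rm s}$ is a finite sum of products $\phi\otimes\psi$ on squares $S$, with
$$\sum\operatorname{side}(S)\|\phi\|_2\|\psi\|_2\lesssim L_2.$$
As in Lemma 8, such a product affects a cell $I$ of layer $m$ only if $|I|\lesssim\operatorname{side}(S)$.

On regular boxes, apply Proposition 4 and the two-dimensional version of (2.1). The terms $A_m^\Delta$ and $A_m^{\rm r}$ give functions $W$ with integrals $O(\Theta^2\|A_m^\Delta\|_2)$ and $O(\Theta^2L_2^{-1/2})$. Let $W_m$ be the sum of all three error functions over all atoms. Then
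$$\frac1n\sum_m\int W_m\lesssim L_1\big(\Theta^{-1/2}+\Theta^2n^{-1/2}+\Theta^2L_2^{-1/2}\big).$$
Choose $\Theta$ first, and then $n$ and $L_2$. Take $E_m=\{\mathcal MW_m>1/L\}$. On the remaining cells the errors have pair norm $O(1/L)$.

It remains to describe the contribution of $A_m^{\rm s}$ on regular boxes. Let $\zeta$ be the coordinate $\xi_k$ that $A$ does not involve. For fixed $\zeta$, the two coordinates of $A$ are affine functions of $y_0$ and of $y_1$, respectively. So each $\phi\otimes\psi$, multiplied by the other two factors of the atom, is a product $U_\zeta(y_0)V_\zeta(y_1)$.

Drop the products that affect no regular box. For the others, $\zeta$ may be restricted to an interval of length $O(\operatorname{side}(S))$, because $|t|\lesssim|I|$. Regularity then gives
$$\iint(|U_\zeta|^2+|V_\zeta|^2)\,dy\,d\zeta\lesssim\Theta^2\operatorname{side}(S)\|\phi\|_2\|\psi\|_2,$$
if we normalize $\|\phi\|_2=\|\psi\|_2$.

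Collect the atoms, the products and $\zeta$ into one Hilbert space index. Up to an error of pair norm $O(K/L)$, the form $H_I$ on each main layer becomes
$$H_I'=|I|^{-2}\iint\mathbf w_I(y_0,y_1)\big[f_0U(y_0),f_1V(y_1)\big]\,dy_0\,dy_1 .$$
Here $U,V$ are Hilbert-valued, are fixed on the layer, and have $L^2$ norms $L^{O(1)}$. The kernel $\mathbf w_I$ is a bump supported in $I\times I$, with values in bounded bilinear forms. Both its marginals vanish, since it is a derivative in both variables.

*Step 7: freezing the Gram operators.* Let $\mathbb E_k^I$ denote averaging on the $k$th generation of dyadic subintervals of $I$. Put $o_k(F,I)=\langle\mathbb E_{k+1}^IF-\mathbb E_k^IF\rangle_{1,I}$. Suppose $\langle F\rangle_{1,I}\le1$ on an ancestor-closed tree with root $R'$. Then
$$\sum_{I\text{ in the tree}}|I|\,o_k(F,I)^2\lesssim(k+1)|R'|.\tag{5.3}$$
To see this, take the Calderón–Zygmund decomposition of $F$. The good part obeys Bessel's inequality. For the bad part, $o_k\lesssim|I|^{-1}\sum|P|\le1$, where the sum is over stopping intervals $P\subset I$ with $|P|\ge2^{-k}|I|$. Each $P$ is counted at most $k+1$ times.

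Subdivide a main layer once more by Step 4. Include $\{\mathcal M_2U+\mathcal M_2V>\Theta'\}$ in every $E_m$. Choose $d=O(\log L)$ and $\tau=L^{-O(1)}$ so that $\Theta'^2(2^{-d/2}+\tau^{1/2})\le1/L$. Let $G_P$ be the average of $U\otimes U^*$ on $P$.

Let $\mathcal T_m$ consist of the dyadic intervals in $R$ that contain a surviving cell of layer $m$, but none of an earlier layer. Let $\delta_m$ be the sum of the martingale differences of $U\otimes U^*$ over $\mathcal T_m$. The sets $\mathcal T_m$ are disjoint, so in Hilbert–Schmidt norm $\sum_m\|\delta_m\|_2^2\lesssim\Theta'^4$.

Add the set $\{\mathcal M\delta_m>\tau/4\}$ to $E_m$. Add also each $P\in\mathcal T_m$ that has a descendant $P'$ within $d$ generations with $\|G_{P'}-G_P\|>\tau/2$. By (5.3), these additions have total measure $L^{O(1)}$, independently of $n$. Do the same for $V$, and choose $n$ large.

Now take any subfamily of a surviving main layer, a maximal cell $R'$ of it, and arbitrary $f_0,f_1$ of size at most $1$ on it. Put $G=G_{R'}$. We have $\|G_P-G\|\le\tau$ on the tree that the subfamily generates in $R'$, and for $d$ generations below that tree. Define
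$$F=(G+\tau)^{-1/2}f_0U,\qquad D_I=\mathbb E_d^IF-\mathbb E_0^IF,\qquad s_I=\langle D_I\rangle_I .$$
Since $G_P\le G+\tau$, the mean of $F$ on each such $P$ has norm at most $\langle f_0\rangle_P$. Bessel's inequality gives $\sum|I|s_I^2\le d|R'|$.

The scalar function $\tilde f_0=\langle(G+\tau)^{-1/2}D_I,U\rangle$ on $I$ satisfies $\langle\tilde f_0\rangle_I\le s_I$, and
$$\big|\mathbb E_d^I(\tilde f_0U)-(\mathbb E_d^I-\mathbb E_0^I)(f_0U)\big|\le2\tau^{1/2}|D_I| .$$
Define $\tilde f_1$ and $s_I'$ in the same way. The smoothness and vanishing marginals of $\mathbf w_I$ give
$$|H_I'(f_0,f_1)-H_I'(\tilde f_0,\tilde f_1)|\lesssim\Theta'^2(\tau^{1/2}+2^{-d})s_Is_I'+\sum_{\max(k,k')\ge d}2^{-k-k'}o_k(f_0U,I)\,o_{k'}(f_1V,I).$$
By Steps 1, 5 and 6, $|H_I'(\tilde f_0,\tilde f_1)|\lesssim(\epsilon+K/L)s_Is_I'$. Summing with (5.3) gives
$$\sum|I||H_I'(f_0,f_1)|\lesssim d(\epsilon+K/L)|R'|.$$
This proves (F). ∎

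## 6. The gain

**Lemma 10.** Let $g,r$ have size at most $1$, with $N_{\mathcal I}(r)\le\nu\le1/2$ and $g$ X-structured. Let $M\ge1$.

1. If $g$ has density at most $M$, then $[g,r]_{\mathcal I}\lesssim K\nu^{1-\eta}M^{1/2}$.
2. Suppose $\mathcal I$ lies in $R$ and $g$ has mass at most $M|R|$. Then $\Lambda_{\mathcal I}(g,r,f,f')\lesssim K\nu^{1-\eta}M^{1/2}|R|$ for $f,f'$ of size at most $1$.

**Proof.** By the $K$-bound we may assume $M\le\nu^{-2}$.

For fixed $M$, part 1 implies part 2 with a loss $\log(1/\nu)$. Indeed, the cells with $\inf_I\mathcal MW_g\approx2^jM$ have shadow $O(2^{-j}|R|)$. On them apply part 1 to $2^{-j}g$ if $2^j\le1/\nu$, and the $K$-bound otherwise.

For $M\le\nu^{-\eta}$, part 1 follows from Lemma 6, after renaming $\eta$. Suppose part 2 is known at $M_0=M\nu^\eta$. Apply Proposition 9 to the pair $(g,r)$, with the seminorm $M_0X$ and $L=1/\nu$. Hypothesis (a) is part 2 at $M_0$. An input as in (b) has $N\lesssim M_0^{-1/2}$. So Lemma 6 gives (b) with constant $M\nu M_0^{-1/2}=\nu^{1-\eta/2}M^{1/2}$, up to an arbitrarily small power of $1/\nu$.

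There are $O(1/\eta)$ steps. Taking the additional loss in each step to be $\nu^{-\eta^2}$ proves the lemma. ∎

For the rest of this section, $\lambda$ is small and $r$ satisfies
$$\|r\|_{\mathcal I}\le1,\qquad X_{\mathcal I}(r)\le\lambda,\qquad Y^\lambda_{\mathcal I}(r)\le\lambda^{1/2}.\tag{6.1}$$

**Lemma 11.** Let $g=|J|^{1/2}\mathcal A(B,b)$, with $\|B\|_{S^2}\le1$ and $\|B\|_{S^1}\le1/\lambda$. Let $\theta,\tau\in[\lambda,1]$. After removing cells of shadow $O(\theta|J|)$, the family $\mathcal I[J]$ has a layering with
$$n\lesssim\theta^{-1}\tau^{-2}\log(1/\lambda)$$
layers and the following property. On the cells of a layer inside any one of its maximal cells, $g=e+\Delta$, where $\Delta$ has size $O(\tau)$ and $[r,e]\lesssim n\theta^{-2}\lambda^{1/9}$.

**Proof.** Rescale so that $|J|\approx1$, the cells have lengths $2^{-k}$ with $k\ge0$, and $B$ is supported in a unit dyadic square. Write $B=UV^{\mathsf T}$ with $\|U\|_2^2,\|V\|_2^2\le1/\lambda$. We view $U,V$ both as Hilbert-valued functions and as operators into $L^2$. Put $\kappa=\lambda^{7/4}$.

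*Projections.* Define increasing orthogonal projections $\Pi_k$, each a direct sum over the dyadic intervals $P$ of length $2^{-k}$. On $P$, start with the restrictions of the parent's subspace. Project $1_PU$ off this subspace. Then add the left singular vectors of the remainder whose singular values exceed $(\kappa|P|/\lambda)^{1/2}$.

Each added vector removes at least $\kappa|P|/\lambda$ from the squared norm of the remainder. So if $d(p)$ counts the vectors added on intervals containing $p$, then $\int d\le1/\kappa$.

Put $U_k=(1-\Pi_k)U$. For dyadic $P$ with $|P|\ge2^{-k}$,
$$\|1_PU_k\|_{S^\infty}^2\le\kappa|P|/\lambda,\qquad\|1_PU_k\|_{S^2}\le\|1_PU\|_{S^2}.\tag{6.2}$$
Define $V_k$ and $d'$ in the same way, and let $B_k=U_kV_k^{\mathsf T}$. The $B_k$ are images of $B$ under decreasing orthogonal projections. The $k$th projection commutes with restriction to dyadic squares of side at least $2^{-k}$. On a dyadic square of side at most $2^{-k}$, the kernel $B-B_k$ has rank at most $d(p)+d'(q)$, for any point $(p,q)$ of the square.

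*The term $\mathcal A(B_k,b)$ on cells with $|I|\ge2^{-k}$.* One of $U_k,V_k$ has an extreme value of $\sigma$. Match it to $r$ by Lemma 5. Attach the Hilbert space index to the variable shared by the two kernels that contain $U_k$ and $V_k$.

For a scalar or Hilbert-valued function $F$, write
$$\mathsf A_F(h,\zeta)=\int\langle F(x+h),F(x)\rangle e^{-2\pi i\zeta x}dx.$$
Plancherel's theorem gives $\|\mathsf A_F\|_2^2=\|F\|_{S^4}^4$. For the kernel $S=f(p+q)F(p+\chi q)$, it gives
$$\|S\|_{S^4}^4=c\iint|\mathsf A_f|^2\,|\mathsf A_F\circ\mathsf L|^2,$$
where $\mathsf L$ is a diagonal map with $\mathsf L,\mathsf L^{-1}$ bounded.

Apply this with $F$ a restriction of $U_k$, and $f$ a restriction of its matched input, to the intervals of length $O(\ell)$ associated with a box. Let $\alpha$ be $\lambda^{-1/2}$ plus the quantity $\alpha(Q)$ of $U$. By (6.2), the weight
$$w=\frac{|\mathsf A_F\circ\mathsf L|^2}{C\kappa\alpha^4\ell^2}$$
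satisfies $\iint w\le1$ and $w\le1/\kappa\le\lambda^{-2}$. So $w\overline{\mathsf A_f}/\|\mathsf A_f\|_{L^2(w)}$ is, up to a reflection, an admissible coefficient for a $Y^\lambda$-atom. Hence $\iint w|\mathsf A_f|^2\lesssim Y^\lambda(f)^2\ell^2$, and
$$\|A\|_{4,Q}\lesssim\kappa^{1/4}Y^\lambda(f)^{1/2}\alpha .$$

The same holds for $V_k$. Thus case 1 of Proposition 4 applies with $\beta=\kappa^{1/2}\lambda^{1/4}=\lambda^{9/8}$. The resulting function $W$ is independent of $k$, and $\int W\lesssim1/\lambda$. Remove the cells inside $\{\mathcal MW>1/(\theta\lambda)\}$. Then
$$[r,\mathcal A(B_k,b)]\lesssim\theta^{-1}\lambda^{1/9}\quad\text{on the cells with }|I|\ge2^{-k}.\tag{6.3}$$

*Local masses.* For a kernel $F$ and a dyadic interval $I$, put
$$\mathfrak m_I(F)=|I|^{-1/2}\sum_S\|1_SF\|_{S^1}\|b\|_S.$$
The sum is over dyadic squares of side $|I|$ whose image under $p+q$ meets $I$. The quantity $\|b\|_S$ is the $L^2$ norm of $b$ on the image of $S$ under $p+\chi q$. On $I$, the function $\mathcal A(F,b)$ is a sum of X-atoms on intervals of length $2|I|$, with mass $O(\mathfrak m_I(F)|I|)$. In particular $\langle\mathcal A(F,b)\rangle_I\lesssim\mathfrak m_I(F)$.

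The function
$$\Xi=\widetilde B^2+\mathcal A\Big(\lambda|U(p)|^2+\lambda|V(q)|^2+\kappa d(p)+\kappa d'(q),\ |b|^2\Big)$$
has integral $O(1)$. Remove the cells inside $\{\mathcal M\Xi>1/\theta\}$.

*Blocks of scales.* Divide the finitely many relevant indices $k$ into $O(\lambda^{-10})$ consecutive *elementary blocks* $[k,l]$ with
$$\|U_k-U_l\|_2^2+\|V_k-V_l\|_2^2\le\lambda^9.$$
This is possible because the increments are orthogonal. Make these blocks the leaves of a balanced binary tree of blocks.

A block $[k,l]$ is *heavy* for $I$ if $\|(B_k-B_l)^\sim\|_I>\tau$. Assign $I$ to the largest block that contains its scale and is either not heavy for $I$ or elementary.

Heaviness passes to smaller cells, so a decreasing chain of cells never returns to a block it has left. By orthogonality at each level of the tree, the number of blocks with $\mathcal M_2(B_k-B_l)^\sim(x)>\tau$ has integral $O(\tau^{-2}\log(1/\lambda))$. The parent of an assigned block is heavy. So after removing cells of shadow $O(\theta)$, every chain uses at most $n$ blocks. Layer the cells by the number of blocks used by them and their ancestors.

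Fix a maximal cell $R$ of a layer. All cells of that layer inside $R$ have the same block $[k,l]$. Put
$$\Delta=\mathcal A(B_k-B_l,b),\qquad e=\mathcal A(B_l,b)+\mathcal A(B-B_k,b).$$
We claim that $B_k-B_l=F_1+F_2$, where $\widetilde F_1$ has size at most $\tau$ on these cells. Moreover $\mathfrak m_{I'}(F_2)\lesssim\tau$ whenever $I'$ is dyadic and one of these cells $I$ satisfies $|I|\le|I'|$ and $I\subset5I'$.

If the block is not elementary, take $F_2=0$. If it is elementary, put $\delta U=U_k-U_l$ and $\delta V=V_k-V_l$, and take
$$F_1=\delta U\,\delta V^{\mathsf T},\qquad F_2=\delta U\,V_l^{\mathsf T}+U_l\,\delta V^{\mathsf T}.$$
The sets $\{\mathcal M_2\widetilde F_1>\tau\}$, over all elementary blocks, have total measure $O(\lambda^8\tau^{-2})$. We remove the cells inside them. Cauchy–Schwarz, (6.2) and the bound on $\mathcal M\Xi$ give
$$\mathfrak m_{I'}(F_2)\lesssim\lambda^{9/2}(\theta\lambda)^{-1/2}\le\tau.$$
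This proves the claim, and shows that $\Delta$ has size $O(\tau)$.

*The term $\mathcal A(B-B_k,b)$.* Write $B-B_k=(B-B_l)-F_1-F_2$. On a dyadic square $S$ of side $|R|$, the rank bound gives
$$\|1_S(B-B_k)\|_{S^1}\le\inf_S(d+d')^{1/2}\big(\|1_SB\|_{S^2}+\|1_SF_1\|_{S^2}\big)+\|1_SF_2\|_{S^1}.$$
By Cauchy–Schwarz and the bound on $\mathcal M\Xi$, we get $\mathfrak m_R(B-B_k)\lesssim\theta^{-1}\kappa^{-1/2}$.

Remove the cells of the layer inside $R$ on which the density of this term exceeds $n\theta^{-2}\kappa^{-1/2}$. Over all layers and all $R$, they have shadow $O(\theta)$. Lemma 6 with $\beta=\lambda$ bounds the pair norm of this term and $r$ by $Cn\theta^{-2}\lambda^{1/8-\eta}$. Together with (6.3), this proves the lemma. ∎

**Proposition 12.** There is an absolute $\gamma\in(0,1/10)$ with the following property. If $r$ satisfies (6.1), $e$ is an N-atom on $J$, and $f,f'$ have size at most $1$, then
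$$\Lambda_{\mathcal I[J]}(\lambda^{-1/2-\gamma}e,r,f,f')\lesssim K\lambda^{\gamma/2}|J| .$$

**Proof.** Let $A$ be a large absolute constant. For $k=1,2,3$ put
$$G_k=\lambda^{-A^{k-4}},\qquad\theta_k=G_k^{-12},\qquad\tau_k=G_k^{-100},\qquad n_k=G_k^{213}.$$
Put also $\theta_0=1$ and $\gamma=A^{-3}$. Call an X-structured function $g$ *$i$-prepared* on a family if:

* its size is at most $1/\theta_i$, and its density is at most $1/(\theta_i\lambda)$;
* for each $k\ge i$, it has a decomposition as in Lemma 11 with $O(n_k)$ layers, with $\Delta$ of size $O(\tau_k)$, and with $[r,e]\lesssim\lambda^{1/10}$.

These properties pass to subfamilies. For large $A$, a function as in Lemma 11 with $B$ of finite rank becomes $i$-prepared after removing cells of shadow $O(\theta_i|J|)$.

In the following two statements, $g_i$ is $i$-prepared and the unlisted inputs have size at most $1$.

* **$(P_k)$** $\Lambda_{\mathcal I}(r,g_1,\dots,g_k,\dots)\lesssim KG_k^{-5}\operatorname{sh}\mathcal I$.
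* **$(Q_k)$** $\Lambda_{\mathcal I[J]}(r,g_1,\dots,g_{k-1},G_k\lambda^{-1/2}e,\dots)\lesssim KG_k^{-1/2}|J|$ for every N-atom $e$ on $J$.

The proposition is $(Q_1)$. We prove $(P_3),(Q_3),(P_2),(Q_2),(P_1),(Q_1)$ in that order.

*$(P_k)$ implies $(Q_k)$.* Write $G=G_k$. The kernel of $G\lambda^{-1/2}e$ has singular values satisfying $\sum s^{4/3}\le G^{4/3}\lambda^{-2/3}$. Split them into three ranges.

The values $s>\lambda G^{10}$ have $\sum s\le G^{-2}/\lambda$. By Lemma 6 they contribute $O(\theta_{k-1}^{-2}G^{-2}\lambda^{-\eta}|J|)$.

The values $s<\lambda G^{-5}$ have $\sum s^2\le G^{-2}$. By the $K$-bound, (2.2) and (2.1), they contribute $O(K\theta_{k-1}^{-2}G^{-1}|J|)$.

The remaining values have $\sum s^2\le G^8$ and $\sum s\le G^3/\lambda$. They give $G^4g_k$, with $g_k$ as in Lemma 11. Prepare $g_k$, and bound the removed cells by the $K$-bound, (2.2) and (2.1). The contribution is
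$$O\big(KG^4(G^{-5}+\theta_k^{1/2}\theta_{k-1}^{-2})|J|\big).$$
For large $A$, all three contributions are $O(KG^{-1/2}|J|)$.

*Proof of $(P_k)$, assuming $(Q_{k+1})$ if $k<3$.* Work inside a maximal cell of length $1$, and restrict the $3-k$ unlisted inputs to it. Add the layer indices of $g_1,\dots,g_k$ at the parameter $\tau_k$. This gives a common layering with $O(n_k)$ layers. Along a chain in one common layer, each original index is constant.

Apply Lemma 8 to each unlisted input, with the seminorm $G_{k+1}\lambda^{-1/2}N$. Remove the cells on which some piece has size exceeding $n_k$. They have shadow $O(1/n_k)$ and contribute $O(K\theta_k^{-2}/n_k)$.

Terms containing a structured piece are bounded by $(Q_{k+1})$. Terms containing a residual $r_m$ are bounded by Lemma 10(1), applied to $\theta_1g_1$ and $r_m/n_k$, with $M=1/\lambda$ and $\nu=\lambda^{1/2}/G_{k+1}$. Both kinds together contribute $O(Kn_k^{C}G_{k+1}^{-1/2})$, with $C$ absolute.

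In the remaining term, each unlisted input has been replaced by its $\Delta_m$. Replace each $g_i$ by its $\Delta$ as well, at total cost $O(n_k^C\lambda^{1/10})$. By the $K$-bound, (2.2), (2.1) and $\sum_m\|\Delta_m\|_2^2\lesssim1$, what is left is at most a constant times
$$K\tau_3^3n_3\quad(k=3),\qquad K\tau_2^2n_2^{1/2}\quad(k=2),\qquad K\tau_1\log n_1\quad(k=1).$$
For large $A$, all these quantities are $O(KG_k^{-5})$. ∎

## 7. Proof of Proposition 3

The exponent $\gamma$ does not depend on $c_0$. Fix $\vartheta=\gamma/4$ and $c_0=\gamma/100$.

Consider the supremum of $\Lambda_{\mathcal I}/\operatorname{sh}\mathcal I$ over all families and all inputs of size at most $1$. Denote it by

* $\omega_N(\nu)$, when some input has $N\le\nu$;
* $\omega_X(\lambda)$, when some input has $X\le\lambda$;
* $\omega_Y(\lambda)$, when some input satisfies (6.1).

We apply Proposition 9 three times, each time to a pair containing the distinguished input. We take $L=1/\lambda$ or $L=1/\nu$.

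First use the seminorm $\lambda^{-1/2-\gamma}N$. Proposition 12 gives (a), and (4.2) gives (b). Hence
$$\omega_Y(\lambda)\lesssim K\lambda^{c_0(1/2+\gamma)-\eta}.$$

Next put $\mu=\lambda^{1-\vartheta}$ and use the seminorm $\max(X/\mu,Y^\mu/\mu^{1/2})$. Lemmas 6 and 7 give (a). Hence
$$\omega_X(\lambda)\lesssim\lambda^{-\eta}\big(K\lambda^\vartheta+\omega_Y(\lambda^{1-\vartheta})\big).$$

Finally use the seminorm $\nu^{-2+2\vartheta}X$. Lemma 10(2) gives (a). Hence
$$\omega_N(\nu)\lesssim\nu^{-\eta}\big(K\nu^\vartheta+\omega_X(\nu^{2-2\vartheta})\big).$$

Since $(1+2\gamma)(1-\vartheta)^2\ge1+\gamma$, these three estimates give
$$\omega_N(\nu)\lesssim K\nu^{c_0(1+\gamma/2)}.$$
So there is $\nu_0>0$, independent of $\mathcal D$, such that $\omega_N(\nu)\le\frac12K\nu^{c_0}$ for $\nu\le\nu_0$.

For arbitrary inputs of size at most $1$, apply Proposition 9 with the seminorm $X/\mu$ and $L=1/\mu$. Lemma 6 and (4.2) give
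$$\Lambda_{\mathcal I}\lesssim\mu^{-\eta}\big(\mu^{-1}+K\mu^{c_0/2}\big)\operatorname{sh}\mathcal I.\tag{7.1}$$
For a small fixed $\mu$, this is at most $(C+\frac12K\nu_0^{c_0})\operatorname{sh}\mathcal I$. Thus (4.2) holds with $\frac12K+C\nu_0^{-c_0}$ in place of $K$. Since $K$ is finite, $K\lesssim1$. This proves the first assertion.

For the second assertion, suppose $\|f_0\|_{1,\mathcal I}\|f_1\|_\infty\le\delta$ with $\delta$ small. Place an X-atom with $|J|=1$ in one of the other two slots. Choose a factor of it with extreme $\sigma$, and split that factor at height $H=\delta^{-1/2}\|f_1\|_\infty$.

By Lemma 5, match the low part to $f_0$. Schur's test gives
$$\|A\|_{\infty,Q}\lesssim H\|f_0\|_{1,\mathcal I}\le\delta^{1/2}.$$
Match the high part to $f_1$. Schur's test and the Hilbert–Schmidt bound give
$$\|A\|_{\infty,Q}\lesssim\min\big(\|f_1\|_\infty\alpha^2/H,\ \alpha\big)\le\delta^{1/4}\alpha^{3/2}.$$

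Apply case 2 of Proposition 4 with $1+\alpha^{3/2}$ in place of $\alpha$. Young's inequality still bounds the integral of (4.4), so the atom contributes $O(\delta^{1/5})$.

For the pair $(f_0,f_1)$, the term $\mu^{-1}$ in (7.1) therefore improves to $\delta^{1/5}\mu^{-1}$. Taking $\mu=\delta^{1/10}$ gives $\Lambda_{\mathcal I}\lesssim\delta^{c_0/40}\operatorname{sh}\mathcal I$. This proves Proposition 3, and with it Theorems 1 and 2. ∎
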